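# The Davenport–Lewis conjecture holds in four variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the gaps between consecutive values at integer points of every irrational positive definite quadratic form in four variables tend to zero. This was known in five or more variables. More generally, for irrational inhomogeneous quaternary forms of any signature, we count the points of size $N$ whose values lie in a bounded window around $N^2$.

## 1. Introduction

The quantitative Oppenheim problem asks how well an irrational quadratic form in $d$ variables approximates a target $\xi$ at points of size at most $N$. Ghosh and Kumaraswamy [GK], following Bourgain [Bo], study it for almost every member of a family of ternary forms, allowing an inhomogeneous shift. We study it for *every* irrational form in four variables, every shift, and targets as large as $N^2$. For definite forms, this is the problem of gaps between values.

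**Previous results.** Davenport and Lewis [DL] conjectured that the gaps between the values of an irrational positive definite form tend to zero when $d\ge5$. Bentkus and Götze [BG] proved this for $d\ge9$, and Götze [Gö] for $d\ge5$. Buterus, Götze, Hille and Margulis [BGHM] treat all signatures and targets up to order $N^2$, again for $d\ge5$.

For $d=3,4$, the results on general forms concern indefinite forms. They include Margulis's theorem, counting results for fixed targets [EMM1, EMM2, MM], and polynomially effective versions [LMWY, Li]. They use the noncompact orthogonal group, and reach neither definite forms nor targets of size $N^2$. To my knowledge, both problems were open for $d=4$ outside special families.

**New results.** Let $Q(x)=x^TAx$, where $A$ is an invertible real symmetric $4\times4$ matrix, and let $\theta\in\mathbb R^4$. Write $\|\cdot\|$ for the distance to the nearest integer matrix or vector.

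The pair $(Q,\theta)$ is *irrational* if $\|\tau A\|+\|\tau A\theta\|>0$ for all $\tau>0$. Equivalently, $Q$ is irrational (not a multiple of a rational form) or $\theta\notin\mathbb Q^4$. The pair is *Diophantine* if, for some $C$, we have $\|\tau A\|+\|\tau A\theta\|\gg\tau^{-C}$ for all $\tau\ge1$. This holds, for example, if some ratio of entries of $A$ is an algebraic irrational.

**Theorem 1.** *Let $Q$ be positive definite. The gaps between consecutive elements of $Q(\mathbb Z^4+\theta)$ tend to zero if and only if $(Q,\theta)$ is irrational. If $Q$ is irrational, the convergence is uniform in $\theta$.*

In particular, the gaps in the Laplace spectrum of every irrational flat $4$-torus tend to zero.

Now allow any signature. Let $\sigma$ be the measure on $\{Q=1\}$ for which $dx=r\,dr\,d\sigma(\omega)$ when $x=\sqrt r\,\omega$. Fix a bounded open set $\Omega\subset\mathbb R^4$ with $\sigma(\Omega)>0=\sigma(\partial\Omega)$, and a bounded interval $I$ of positive length. For real $N$, put
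$$\mathcal N(N,\theta)=\#\{x\in(\mathbb Z^4+\theta)\cap N\Omega:\ Q(x)\in N^2+I\}.$$

**Theorem 2.** *(a) Suppose $(Q,\theta)$ is irrational for all $\theta$ in a compact set $\mathcal K$. Then for all large $N$, uniformly in $\theta\in\mathcal K$,*
$$\frac{N^2}{\log\log N}\ll\mathcal N(N,\theta)\ll N^2\log\log N.$$
*(b) If $(Q,\theta)$ is Diophantine, then $\mathcal N(N,\theta)\sim|I|\,\sigma(\Omega)N^2$.*

This gives Oppenheim's theorem with a range of targets of optimal order.

**Corollary 3.** *If $Q$ is indefinite and irrational, there is $c>0$ such that*
$$\lim_{N\to\infty}\ \sup_{\theta}\ \sup_{|\xi|\le cN^2}\ \min_{x\in\mathbb Z^4+\theta,\ |x|\le N}|Q(x)-\xi|=0.$$

In contrast with $d\ge5$, irrationality alone does not give the asymptotic formula. Take $Q=x_1^2+x_2^2+x_3^2+\alpha^2x_4^2$ with $\alpha>0$. If $\alpha=a/b$ and $n$ is odd, Jacobi's formula gives at least $8\sum_{l\mid n}l$ representations of $a^2n$. So for each $k$, the set of $\alpha$ such that $\#\{x\in\mathbb Z^4:|Q(x)-\xi|<1\}>k\xi$ for some $\xi>k$ is open and dense. By Baire's theorem, some irrational forms have this property for every $k$.

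The proofs use Ratner's theorems and give no rate of convergence. They do not cover ternary forms.

**Method.** Fix $0\le f\in C_c^\infty(\mathbb R^4\setminus\{0\})$, write $e(z)=e^{2\pi iz}$, and put
$$S(t)=\sum_{x\in\mathbb Z^4+\theta}f(x/N)\,e(tQ(x)).$$
The count is an integral of $S(t)e(-N^2t)$. In four variables the typical size of $S(t)$ is $N^2$, which is also the size of the main term. Estimates for $|S|$ alone, as in [Gö, BGHM], therefore cannot succeed.

We obtain cancellation from the absence of eigenvalues for certain unipotent flows (§4). To use it, we prove that $S/N^2$ is uniformly integrable unless $(Q,\theta)$ is very close to a rational pair of small height (§3). In that remaining case we use Kloosterman's method (§6).

The use of Ratner's theory for theta sums follows Marklof [Ma]. Our height function is that of Benoist and Quint [BQ], which builds on [EMM1]. The idea of combining a contraction inequality with an avoidance estimate appears in [Ki, KMW].

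### Reduction to two propositions

Throughout, $\theta$ lies in a fixed compact set $\mathcal K$ and $N$ is large. Constants may depend on all fixed data, but never on $N$ or $\theta$.

Fix $0<\delta<1/10$. Call $(N,\theta)$ *resonant* if there is a real $\tau$ with
$$1\le\tau\le N^\delta,\qquad\|\tau A\|\le N^{\delta-2},\qquad\|\tau A\theta\|\le N^{\delta-1}.\tag{1}$$

**Proposition A.** *Uniformly over non-resonant pairs, as $N\to\infty$,*
$$\sum_{x\in\mathbb Z^4+\theta}f(x/N)\,1_I(Q(x)-N^2)=|I|N^2\int f\,d\sigma+o(N^2).$$

**Proposition B.** *Let $\delta$ be a sufficiently small absolute constant. Suppose $(Q,\theta)$ is irrational for all $\theta\in\mathcal K$, that $\int f\,d\sigma>0$, and that $0\le\psi\in C_c^\infty(\mathbb R)$ is nonzero. For resonant pairs with $N$ large,*
$$\frac{N^2}{\log\log N}\ll\sum_{x\in\mathbb Z^4+\theta}f(x/N)\,\psi(Q(x)-N^2)\ll N^2\log\log N.$$

Theorem 2(a) follows by taking smooth majorants and minorants of $1_I$, and of $1_\Omega$ near $\{Q=1\}$. A Diophantine pair has no large resonant $N$ if $\delta$ is small enough, so Proposition A gives 2(b).

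Theorem 1 follows from 2(a) with $I=(0,\varepsilon)$, taking $\mathcal K=\{\theta\}$ or $[0,1]^4$. For its converse, the values of a rational pair lie in an arithmetic progression.

For Corollary 3, apply 2(a) to $\pm Q$. For $|\xi|\ge\xi_0(\varepsilon)$ this solves $|Q(x)-\xi|<\varepsilon$ with $|x|\le C|\xi|^{1/2}$, where $C$ depends only on $Q$. For $|\xi|\le\xi_0$, use the density of $Q(\mathbb Z^4+\theta)$ in $\mathbb R$ [MM] and the compactness of $[0,1]^4\times[-\xi_0,\xi_0]$.

## 2. Theta sums and lattices

Let $\mathrm{SL}_2(\mathbb R)$ act on $\mathbb R^9=\mathbb R^4\oplus\mathbb R^4\oplus\mathbb R$ by $2\times2$ matrices on the first two summands, and trivially on the third. In particular,
$$a_R(y,x,k)=(Ry,x/R,k),\qquad u_t(y,x,k)=(y+tx,x,k).$$
The lattices
$$\Lambda_\theta=\{((2A)^{-1}n,\ m+2k\theta,\ k):n,m\in\mathbb Z^4,\ k\in\mathbb Z\}$$
form a compact family. For a discrete subgroup $W$, let $[W]$ be the exterior product of a basis, defined up to sign. Put
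$$H(t)=\max\{|a_Nu_t[W]|^{-1}:W\subset\Lambda_\theta\text{ of rank }5\}.$$

**Lemma 4.** $|S(t)|\ll N^2H(t)^{1/2}$.

*Proof.* Expand $|S(t)|^2$ as a sum over pairs $(x,p-x)$ with $p\in\mathbb Z^4+2\theta$. Since $Q(x)-Q(p-x)=2x^TAp-Q(p)$, Poisson summation in $x$ gives
$$|S(t)|^2\ll N^4\sum_{|p|\ll N}\sum_{n\in\mathbb Z^4}(1+N|n+2tAp|)^{-20}\ll N^4\sum_v|v|^{-20}.$$
Here $v$ runs over the vectors of $a_Nu_t\Lambda_\theta$ with last coordinate $1$. They form a translate of $\Lambda'=a_Nu_t\Lambda_\theta\cap\{k=0\}$. Let $v^*$ be a shortest such vector.

The lattice $\Lambda'$ is self-dual for the $\mathrm{SL}_2$-invariant symplectic form $2(y^TAx'-x^TAy')$. By Mahler's transference theorem, its successive minima satisfy $\lambda_i\lambda_{9-i}\asymp1$. So any translate of $\Lambda'$ has
$$\ll\prod_i(1+r/\lambda_i)\ll r^8/(\lambda_1\cdots\lambda_4)$$
points in a ball of radius $r\ge1$. The sum over $v$ is therefore $\ll|v^*|^{-12}/(\lambda_1\cdots\lambda_4)$.

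Finally, $v^*$ and vectors attaining $\lambda_1,\dots,\lambda_4$ span a rank $5$ subgroup of covolume at most $|v^*|\lambda_1\cdots\lambda_4$. ∎

## 3. The tail estimate

Fix an integer $T\ge1$ and let $\mathfrak m=\{t:N^{-3/2}\le|t|\le T\}$.

**Proposition 5.** *There is $c>0$ such that, for non-resonant $(N,\theta)$ and all $R\ge1$,*
$$\operatorname{meas}\{t\in\mathfrak m:H(t)>R^4\}\ll R^{-2-c}.$$

Below, $J\subset[-T,T]$ is a unit interval with integer endpoints.

### 3.1. Two facts about representations

Let $w$ lie in a fixed finite-dimensional representation of $\mathrm{SL}_2(\mathbb R)$. Write $w_j$ for its isotypic component of highest weight $j$, and put $|w|_R=\max_jR^j|w_j|$. The element $a_R$ multiplies vectors of weight $i$ by $R^i$.

The weight $j$ part of $u_tw_j$ is a polynomial in $t$ whose coefficients determine $w_j$. Hence
$$\sup_{t\in J}|a_Ru_tw|\asymp|w|_R\qquad(R\ge1).\tag{2}$$

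Let $b\ge2$ be an integer and $g_s=a_bu_{s/b^2}$. Let $\mathbb E_s$ denote the average over the integers $0\le s<b^2$. If $w=w_j\ne0$ and $j\ge1$, then uniformly in $b$,
$$\mathbb E_s|g_sw|^{-3/(2j)}\ll b^{-1/2}|w|^{-3/(2j)}.\tag{3}$$

To prove (3), we may project to an irreducible summand and assume $|w|=1$. Let $p(t)$ be the weight $j$ coordinate of $u_tw$. The coordinate of weight $j-2i$ is then a fixed nonzero multiple of $p^{(i)}(t)$. Let $\rho(t)$ be the minimum of $1$ and the distance from $t$ to the complex roots of $p$.

On $[0,1]$ we have $|p(t)|\gg\rho(t)^j$ and $\max_i|p^{(i)}(t)|\gg1$. Thus $|a_bu_tw|\gg b^j(\rho(t)+b^{-2})^j$. Since $\mathbb E_s(\rho(s/b^2)+b^{-2})^{-3/2}\ll b$, (3) follows.

### 3.2. A contracting height function

All weights in $\bigwedge^k\mathbb R^9$ lie in $[-4,4]$. For small $\eta>0$ put $\eta_k=\eta^{k(9-k)}$. For $w\in\bigwedge^k\mathbb R^9$ with $1\le k\le8$, define
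$$\varphi(w)=\sup\{R>0:|w|_R\le\eta_k\}=\begin{cases}\min_{j\ge1}(\eta_k/|w_j|)^{1/j}&\text{if }|w_0|\le\eta_k,\\0&\text{otherwise.}\end{cases}$$
Let $\Phi(\Lambda)$ be the supremum of $\varphi([W])$ over primitive subgroups $W\subset\Lambda$ of ranks $1,\dots,8$. Writing $|g|$ for the norm of $g\in\mathrm{SL}_2(\mathbb R)$, we have, uniformly in $\eta$,
$$|g|^{-1}\varphi(w)\ll\varphi(gw)\ll|g|\varphi(w).\tag{4}$$
We take $\eta$ so small that $\Phi(u_t\Lambda_\theta)\le1$ for $|t|\le T$. Then $\Phi$ is finite on $\mathrm{SL}_2(\mathbb R)\Lambda_\theta$.

**Lemma 6.** *Given $\varepsilon>0$, one can choose $b$, $\eta$ and $R_0\ge1$ so that every $\Lambda\in\mathrm{SL}_2(\mathbb R)\Lambda_\theta$ with $\Phi(\Lambda)>R_0$ satisfies*
$$\mathbb E_s\Phi(g_s\Lambda)^{3/2}\le b^{\varepsilon-1/2}\Phi(\Lambda)^{3/2}.$$

*Proof.* By (4), each $g_s$ changes $\varphi$ by a factor at most $K=K(b)\ge1$. Put $R_0=2K^2$ and $R=\Phi(\Lambda)/R_0>1$. Only subgroups with $\varphi([W])>R$ matter in the supremum defining $\Phi(g_s\Lambda)$. We claim there is at most one of each rank, if $\eta$ is small in terms of $b$.

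Suppose $W\ne W'$ are two such subgroups of rank $k$. Let $W_-$ be their intersection and $W_+$ the primitive hull of their sum. These have ranks $k-i$ and $k+i$ for some $i\ge1$. For every $g$ we have the standard covolume inequality [EMM1, Lemma 5.6]
$$|g[W_-]|\,|g[W_+]|\le|g[W]|\,|g[W']|.$$
Take $g=a_Ru_t$ with $t\in[0,1]$. The squared norms are polynomials of bounded degree in $t$, so the supremum of a product is comparable to the product of the suprema. By (2),
$$|[W_-]|_R\,|[W_+]|_R\ll\eta_k^2=\eta^{2i^2}\eta_{k-i}\eta_{k+i}.$$

On the other hand, a primitive subgroup $W''$ of rank $1\le l\le8$ has $\varphi([W''])\le R_0R$. Hence $|[W'']|_R\ge(2R_0)^{-4}\eta_l$. For $l=0,9$ we have $|[W'']|_R\asymp1=\eta_l$. Thus $R_0^{-8}\ll\eta^2$, which is false for small $\eta$. This proves the claim.

For each of the at most eight remaining vectors $w=[W]$, apply (3) to a component $w_j$ attaining the minimum in $\varphi(w)$. Summing gives $\mathbb E_s\Phi(g_s\Lambda)^{3/2}\le Cb^{-1/2}\Phi(\Lambda)^{3/2}$ with $C$ absolute. Choose $b$ with $b^\varepsilon\ge C$. ∎

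By itself, Lemma 6 gives only $R^{-2+\varepsilon}$ in Proposition 5. The further saving comes from non-resonance.

### 3.3. Detecting resonance

Write $\bigwedge^5\mathbb R^9=V_0\oplus\dots\oplus V_4$ for the isotypic decomposition. This space has dimension $126$ and contains the lattice $\Delta=\bigwedge^5\Lambda_\theta$.

The weight $-4$ space is the line spanned by the unit Plücker vector $e_-$ of $\{y=0\}$. So $V_4$ is irreducible of dimension $5$, and is spanned by the vectors $u_te_-$. Odd weights occur only in $\bigwedge^5\{k=0\}$, which therefore contains $V_3$.

Regard $n,m,k$ in the definition of $\Lambda_\theta$ as linear coordinates on $\mathbb R^9$. For $v\in\bigwedge^5\mathbb R^9$, define a $4\times5$ matrix $\pi(v)$ as follows. Its $(i,j)$ entry is the value on $v$ of the form obtained from $dm_1\wedge\dots\wedge dm_4\wedge dk$ by replacing the $j$th factor with $dn_i$.

Then $\pi(\Delta)$ consists of integer matrices, and the first four columns of $\pi$ vanish on $V_3$. The vector $u_te_-$ represents the subspace $n=2tA(m+2k\theta)$, so
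$$\pi(u_te_-)=t\,(2A\mid4A\theta).\tag{5}$$

**Lemma 7.** *Suppose $v\in\Delta$ satisfies $\pi(v)\ne0$ and $|v_j|\le N^{j-4+\delta/2}$ for $0\le j\le4$. Then $(N,\theta)$ is resonant.*

*Proof.* By (5), $\pi(v_4)=\tau_0(2A\mid4A\theta)$ with $|\tau_0|\ll N^{\delta/2}$. This differs from the nonzero integer matrix $\pi(v)$ by $O(N^{\delta/2-2})$ in the first four columns and by $O(N^{\delta/2-1})$ in the last. Hence $|\tau_0|\gg1$, and a bounded integer multiple of $4|\tau_0|$ satisfies (1). ∎

Put $\kappa=\delta/10$.

**Lemma 8.** *If $(N,\theta)$ is non-resonant, then $H(t)\le N^{4-4\kappa}$ on $\mathfrak m$.*

*Proof.* Otherwise $|a_Nu_tv|<N^{4\kappa-4}$ for some nonzero $v\in\Delta$ and $t\in\mathfrak m$. The weight $i$ part of $u_tv$ is then $O(N^{4\kappa-4-i})$. Therefore
$$|v_j|\ll N^{j-4+4\kappa},\qquad v_4=\lambda u_{-t}e_-+O(N^{4\kappa-2}).$$
Here $|\lambda|\gg1$, because $|v|\gg1$. The first four columns of $\pi(v)$ are $-2\lambda tA+O(N^{4\kappa-2})$, which is nonzero since $|t|\ge N^{-3/2}$. Lemma 7 gives a contradiction. ∎

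### 3.4. Avoidance

We use the following case of the Kleinbock–Margulis theorem [KM, Theorem 5.2]. Let $h:\mathbb R\to\mathrm{GL}_n(\mathbb R)$ be polynomial of bounded degree, and suppose $\sup_J|h(t)[W]|\gg1$ for every nonzero subgroup $W\subset\mathbb Z^n$. Then the set of $t\in J$ for which $h(t)\mathbb Z^n$ has a nonzero vector shorter than $\epsilon$ has measure $O(\epsilon^{c})$. Here $c>0$ depends only on $n$ and the degree.

**Lemma 9.** *Let $(N,\theta)$ be non-resonant. Suppose $N=MD$ and $1\le P^2\le\min(M,D,N^{\delta/3})$. Let $\phi$ be the linear map multiplying $V_j$ by $D^{4-j}$. Then, for an absolute $c_1>0$,*
$$\operatorname{meas}\{t\in J:|\phi\,a_Mu_tv|<P^{1/252}\text{ for some }0\ne v\in\Delta\}\ll P^{-c_1}.$$

*Proof.* We may assume $P$ is large. The map $\phi$ commutes with $\mathrm{SL}_2(\mathbb R)$. We apply the quoted theorem to $P^{-1/126}\phi\,a_Mu_t\Delta$. By (2), it suffices to prove $|\phi[W]|_M\ge P$ for every subgroup $W\subset\Delta$ of rank $r\ge1$.

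Suppose this fails for $w=[W]$. Decompose $\bigwedge^r(\bigoplus V_j)$ into the invariant summands $\bigotimes_j\bigwedge^{r_j}V_j$. The map $\phi$ is the identity on $\bigwedge^rV_4$, and multiplies every other summand by at least $D$. So
$$1\ll|w|\ll P,\qquad w=w^*+O(P/D),\qquad w^*\in\textstyle\bigwedge^rV_4.$$
Thus $|w^*|\gg1$ and $r\le5$.

For $1\le r\le4$, the highest weights in $\bigwedge^rV_4$ belong to $\{2,4,6\}$. This gives $|\phi w|_M\gg M^2$, a contradiction.

Hence $r=5$, and the real span of $W$ is the graph of a linear map $\bigoplus_{j\le3}L_j$, where $L_j:V_4\to V_j$. The component of $w$ in $\bigwedge^4V_4\otimes V_j$ has size $\asymp|w^*||L_j|$. By the Clebsch–Gordan formula, every highest weight in this summand is at least $4-j$. Therefore
$$|L_j|\ll P(DM)^{j-4}=PN^{j-4}.$$

The span of $W$ contains a vector $u_1e_-+O(P/N)$, so by (5) the map $\pi$ does not vanish on it. By Minkowski's second theorem, $W$ has five independent vectors of length $O(P)$. One of them, $v$, has $\pi(v)\ne0$, and it satisfies $|v_j|\ll P^2N^{j-4}$. Lemma 7 gives a contradiction. ∎

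### 3.5. Proof of Proposition 5

By Lemma 8, we may assume that $R$ is large and $R\le N^{1-\kappa}$. Put $\gamma=\kappa/5000$ and $\varepsilon=\min(\gamma,c_1\kappa)/8$, and fix $b,\eta,R_0$ by Lemma 6.

Choose $n$ with $b^n\le N<b^{n+1}$. For $t\in J$ put
$$t_i=b^{-2i}\lfloor b^{2i}t\rfloor,\qquad\Lambda_i=a_{b^i}u_{t_i}\Lambda_\theta.$$
Then $\Lambda_{i+1}=g_s\Lambda_i$, where $s$ is the next base $b^2$ digit of $t$. These digits are independent and uniformly distributed.

The lattice $a_Nu_t\Lambda_\theta$ differs from $\Lambda_n$ by a bounded group element. So $H(t)>R^4$ implies $\Phi(\Lambda_n)\gg R$.

Let $\mathcal E_m$ be the set of $t\in J$ with $H(t)>R^4$ for which $m<n$ is the last index with $\Phi(\Lambda_m)\le R_0$. Such an index exists because $\Phi(\Lambda_0)\le1$. Put $M=b^m$ and $D=N/M$. By (4), $\mathcal E_m$ is empty unless $D\gg R$.

Let $\mathcal C$ be an interval of length $M^{-2}$ on which $t_m$ is constant. Use (4) for the step from $m$ to $m+1$, Lemma 6 for the later steps, and then Markov's inequality. This gives
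$$\operatorname{meas}(\mathcal E_m\cap\mathcal C)\ll R^{-3/2}D^{\varepsilon-1/2}\operatorname{meas}(\mathcal C).\tag{6}$$
Summing a geometric series, the indices with $D>R^{1+\gamma}$ contribute $O(R^{-2-\gamma/4})$.

Suppose now that $R\ll D\le R^{1+\gamma}$. Then $M\ge R^{\kappa/2}$, so Lemma 9 applies with $P=R^{\kappa/4}$. If $t\in\mathcal E_m\cap\mathcal C$, choose $0\ne v\in\Delta$ with $|a_Nu_tv|<R^{-4}$. For every $t'\in\mathcal C$,
$$a_Mu_{t'}v=u_{M^2(t'-t)}\,a_D^{-1}\,a_Nu_tv.$$
The $V_j$ component of this vector is $O(D^jR^{-4})$. Hence
$$|\phi\,a_Mu_{t'}v|\ll(D/R)^4\le R^{4\gamma}=o(P^{1/252}).$$
By Lemma 9, the intervals $\mathcal C$ that meet $\mathcal E_m$ have total length $O(R^{-c_1\kappa/4})$. By (6), these indices contribute $O(R^{-2+\varepsilon-c_1\kappa/4})$ in all. Summing over $J$ finishes the proof. ∎

## 4. Cancellation

We recall the Schrödinger–Weil representation [We]. The group $\mathcal J=\mathrm{Mp}_8(\mathbb R)\ltimes\mathcal H$ acts continuously on Schwartz functions on $\mathbb R^4$. The Heisenberg group $\mathcal H$ acts by translations, modulations and scalars. Its Lie algebra $\mathfrak h$ is spanned by the operators $i$, $ix_j$ and $\partial_j$.

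The functional $f\mapsto\sum_{m\in\mathbb Z^4}f(m)$ is invariant under a lattice $\Gamma\subset\mathcal J$. This lattice meets $\mathcal H$ cocompactly and projects onto a subgroup of finite index in $\mathrm{Sp}_8(\mathbb Z)$. Thus
$$\Theta(g\Gamma)=\sum_{m\in\mathbb Z^4}(g^{-1}f)(m)$$
is continuous on $X=\mathcal J/\Gamma$, and the projection $X\to X_0=\mathrm{Sp}_8(\mathbb R)/\mathrm{Sp}_8(\mathbb Z)$ is proper.

The operators $iQ(x)$, $x\cdot\nabla+2$ and $i\nabla^TA^{-1}\nabla$ span a Lie algebra $\mathfrak g\cong\mathfrak{sl}_2(\mathbb R)$. The corresponding connected subgroup $G\subset\mathrm{Mp}_8(\mathbb R)$ has finite centre. In this section, define $u_t,a_N\in G$ and $h_\theta\in\mathcal H$ by
$$u_tf=e(-tQ)f,\qquad(a_Nf)(x)=N^2f(Nx),\qquad(h_\theta f)(x)=f(x-\theta).$$
Put $U=\{u_t\}$ and $z(t)=a_Nu_th_\theta\Gamma$. Then
$$S(t)=N^2\Theta(z(t)),\qquad u_sz(t)=z(t+s/N^2).\tag{7}$$

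We use three standard theorems.

* **Ratner [Ra].** Every $U$-invariant ergodic probability measure on $X$ is the invariant measure on a closed orbit of a closed connected subgroup $L\supset U$.
* **Ratner [Ra] and Shah [Sh, Theorem 1.4].** The closure of the $G$-orbit of the identity coset $z_0\in X_0$ is the support of a $G$-invariant, $G$-ergodic probability measure $\mu_0$. For $t$ uniform in $[-T,T]$, the distribution of $a_Nu_tz_0$ tends to $\mu_0$.
* **Howe–Moore.** In a unitary representation of $G$, every eigenvector of $U$ is fixed by $G$. In particular, $\mu_0$ is $U$-ergodic.

**Lemma 10.** *Let $\nu$ be a $U$-invariant ergodic probability measure on $X$ projecting to $\mu_0$. Then $\nu$ is invariant under a conjugate of $G$ that contains $U$. Consequently $U$ has no nontrivial eigenvalue in $L^2(\nu)$.*

*Proof.* Let $L$ be given by Ratner's theorem, with Lie algebra $\mathfrak l$. Its closed orbit projects onto $\operatorname{supp}\mu_0$, which is $G$-invariant. Stabilizers of points of $X_0$ are countable. So the image of $L$ in $\mathrm{Sp}_8(\mathbb R)$ meets the image of $G$ in a $\sigma$-compact subgroup of countable index. Such a subgroup is open, and hence is the whole image of $G$. Therefore $\mathfrak g\subset\mathfrak l+\mathfrak h$.

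A Levi subalgebra of $\mathfrak l\cap(\mathfrak g+\mathfrak h)$ is thus a Levi subalgebra of $\mathfrak g+\mathfrak h$. By Malcev's conjugacy theorem, there is $h\in\mathcal H$ such that $\mathfrak l'=\operatorname{Ad}(h)\mathfrak l$ contains $\mathfrak g$.

Since $U\subset L$, the algebra $\mathfrak l'$ also contains $\operatorname{Ad}(h)(iQ)$, which equals $iQ(x+y)$ for some $y\in\mathbb R^4$. Hence it contains
$$[\,i\nabla^TA^{-1}\nabla,\ iQ(x+y)-iQ(x)\,]=-4\,y\cdot\nabla.$$
So $\mathfrak l'$ contains $\operatorname{Ad}(\exp(y\cdot\nabla))\mathfrak g$, a conjugate of $\mathfrak g$ containing $iQ(x+y)$. Conjugating by $h^{-1}$ proves the first assertion. The second follows from Howe–Moore. ∎

**Proposition 11.** *Let $\Psi$ be bounded and continuous on $X$, and let $w\in C_c(\mathbb R)$. Then, uniformly in $\theta$,*
$$\int\Psi(z(t))\,e(-N^2t)\,w(t)\,dt\longrightarrow0\qquad(N\to\infty).$$

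*Proof.* Take any sequence $(N_i,\theta_i)$ with $N_i\to\infty$, and choose $T$ with $\operatorname{supp}w\subset[-T,T]$. Let $\mu_i$ be the distribution of $z(t)$ for $t$ uniform in $[-T,T]$.

The projections of $\mu_i$ tend to $\mu_0$. By properness, a subsequence converges to a probability measure $\mu$, which is $U$-invariant by (7). Since $\mu_0$ is $U$-ergodic, almost every ergodic component of $\mu$ projects to $\mu_0$.

We now average over shifts, as in van der Corput's method (compare [Ve]). Put
$$\Psi_Y(z)=\frac1Y\int_0^Y\Psi(u_sz)e(-s)\,ds.$$
By (7) and the uniform continuity of $w$, replacing $\Psi$ by $\Psi_Y$ changes the integral by $o(1)$ for fixed $Y$. Along the subsequence, the upper limit of its absolute value is therefore $\ll\int|\Psi_Y|\,d\mu$.

By Lemma 10 and the mean ergodic theorem, $\Psi_Y\to0$ in $L^2(\nu)$ as $Y\to\infty$, for almost every component $\nu$. Dominated convergence gives $\int|\Psi_Y|\,d\mu\to0$. ∎

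## 5. Proof of Proposition A

By the Beurling–Selberg construction, $1_I$ has continuous integrable majorants and minorants with compactly supported Fourier transform, arbitrarily close to it in $L^1$. It suffices to treat such a function $\psi$, with $\operatorname{supp}\widehat\psi\subset[-T,T]$. We have
$$\sum_xf(x/N)\psi(Q(x)-N^2)=\int S(t)e(-N^2t)\widehat\psi(t)\,dt.\tag{8}$$

For invertible symmetric $B$ and Schwartz $W$, the formula for the Fourier transform of a complex Gaussian gives
$$\Big|\int W(x)\,e(\tfrac12x^TBx+y\cdot x)\,dx\Big|\le|\det B|^{-1/2}\int|\widehat W|.\tag{9}$$

For $|t|\le N^{-3/2}$, Poisson summation gives $S(t)=\int f(x/N)e(tQ(x))\,dx+O(N^{-10})$. By (9), this last integral is $O(t^{-2})$ for all $t\ne0$. So the range $|t|\le N^{-3/2}$ contributes to (8)
$$\int f(x/N)\psi(Q(x)-N^2)\,dx+O(N^{3/2})=N^2\int\psi\int f\,d\sigma+o(N^2).$$
Here we used that the image of $f\,dx$ under $Q$ has a bounded continuous density, equal to $\int f\,d\sigma$ at $1$.

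For the range $\mathfrak m$, put $\Psi=\Theta\min(1,Y/|\Theta|)$ with $Y\ge1$. Lemma 4 and Proposition 5 give
$$\operatorname{meas}\{t\in\mathfrak m:|\Theta(z(t))|>y\}\ll y^{-1-c/2}.$$
Hence $\int_{\mathfrak m}|\Theta-\Psi|(z(t))\,dt\ll Y^{-c/2}$. By (7) and Proposition 11, the range $\mathfrak m$ contributes $O(N^2Y^{-c/2})+o(N^2)$ for each fixed $Y$. Let $Y\to\infty$. ∎

## 6. Proof of Proposition B

Write $\lessapprox$ for $\ll N^{C\delta}$ with $C$ absolute.

### 6.1. An integer polynomial

Take $\tau$ as in (1). Replace $\tau A$ and $\tau A\theta$ in $\tau(x^TAx+2x\cdot A\theta)$ by the nearest integer matrix and vector. Divide the resulting polynomial, and also $\tau$, by the greatest common divisor of its coefficients. We obtain
$$Q(x+\theta)=Q(\theta)+F(x)/\tau+E(x),\qquad F(x)=dF_0(x)+\beta\cdot x.$$
Here $F_0$ is a primitive integral quadratic form, $\beta\in\mathbb Z^4$, and $\gcd(d,\beta_1,\dots,\beta_4)=1$. We have $1\ll\tau\le N^\delta$, and the coefficients of $F$ are $O(\tau)$. The quadratic coefficients of $E$ are $O(N^{\delta-2})$, and its linear coefficients are $O(N^{\delta-1})$.

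Moreover,
$$\tau\to\infty\quad\text{as }N\to\infty,\text{ uniformly in }\theta\in\mathcal K.\tag{10}$$
Otherwise, along a subsequence, $F$ is constant while $\tau$ and $\theta$ converge. The limit would be a rational pair $(Q,\theta)$ with $\theta\in\mathcal K$.

Define
$$W(x)=f\Big(\frac{x+\theta}N\Big)\psi\big(Q(x+\theta)-N^2\big),\qquad W_n(x)=f\Big(\frac{x+\theta}N\Big)\psi\Big(Q(\theta)+\frac n\tau+E(x)-N^2\Big).$$
These agree on $\{F=n\}$. The sum in Proposition B is thus $\sum_nr(n)$, where $r(n)=\sum_{x\in\mathbb Z^4,\,F(x)=n}W_n(x)$. Only $n=\tau N^2+O(N^{2\delta})$ occur, and $\partial^\alpha W_n\ll_\alpha N^{(\delta-1)|\alpha|}$.

Let $B$ be the Hessian matrix of $F$, and put
$$\mathcal D=2|\det B|,\qquad n^*=\mathcal D\big(n+\tfrac12\beta^TB^{-1}\beta\big).$$
For the $n$ that occur, $n^*$ is an integer with $0<n^*\le N^3$.

### 6.2. Kloosterman's method

We follow the classical argument (see [IK, Chapter 20]), tracking the dependence on $F$. For $(a,q)=1$, $c\in\mathbb Z^4$ and $l\in\mathbb Z$, put
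$$\mathcal G_q(a,c)=\sum_{x\bmod q}e\Big(\frac{aF(x)+c\cdot x}q\Big),\qquad K_q(c,l)=\sideset{}{^*}\sum_{a\bmod q}\mathcal G_q(a,c)\,e\Big(\frac{l\bar a-an}q\Big).$$
Squaring and differencing gives
$$|\mathcal G_q(a,c)|^2\le q^4\,\#\{h\bmod q:Bh\equiv0\}\le q^4\mathcal D.\tag{11}$$

If $(q,\mathcal D)=1$, completing the square gives
$$\mathcal G_q(a,c)\,e\Big(\frac{-an}q\Big)=\chi(q)q^2\,e\Big(\frac{-a\overline{\mathcal D}n^*+\bar ac'+c''}q\Big).\tag{12}$$
Here $\chi(q)=\big(\frac{\det B}q\big)$ is the Jacobi symbol. The integers $c',c''$ do not depend on $a$, and vanish when $c=0$.

Write $q=q_1q_2$ with $(q_1,\mathcal D)=1$ and $q_2\mid\mathcal D^\infty$, and factor $K_q$ by the Chinese remainder theorem. Weil's bound for Kloosterman sums modulo $q_1$, together with (11) modulo $q_2$, gives
$$K_q(c,l)\ll k(q):=\mathcal D^{1/2}q_1^{5/2+\delta}(q_1,n^*)^{1/2}q_2^3.$$
Summing first over $q_1$ and using the divisor bound, we find
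$$\sum_{q\le Y}k(q)q^{-3}\lessapprox Y^{1/2+\delta}\qquad(Y\ge1).\tag{13}$$

Write $r(n)=\int_0^1\sum_xW_n(x)e(t(F(x)-n))\,dt$, and use the Farey dissection of order $Y=\lfloor N\rfloor$. The arc at $a/q$ contains all $t=a/q+z$ with $|z|<1/(2qY)$, and lies within $|z|\le1/(qY)$. For fixed $q$ and $z$, membership in the arc is the condition that $\bar a$ lie in an interval modulo $q$. Completing such a sum over $a$ costs a factor $O(\log2q)$.

By Poisson summation, the integrand at $a/q+z$ is
$$q^{-4}e(-an/q)\sum_c\mathcal G_q(a,c)\,\mathcal I(z,c/q),\qquad\mathcal I(z,y)=\int W_n(x)\,e\big(z(F(x)-n)-y\cdot x\big)\,dx.$$
Put $Z=|z|+N^{-2}$. The trivial bound and (9) give $\mathcal I\lessapprox Z^{-2}$. Integration by parts gives $\mathcal I\ll_jN^4(N^{1+\delta}Z/|y|)^j$ for every $j$.

We may therefore discard the terms with $|c|>qN^{1+2\delta}Z$. This leaves $\lessapprox1$ vectors $c$. The remaining terms with $c\ne0$ have $Z\ge N^{-1-2\delta}/q$, and so do those with $c=0$ and $|z|\ge1/(2qY)$. The integral of $Z^{-2}$ over this range is $\lessapprox qN$. By (13), all these terms contribute
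$$\lessapprox\sum_{q\le N}k(q)q^{-4}\cdot qN\lessapprox N^{3/2}.$$

What remains has $c=0$ and a complete sum over $a$. By the same estimates, we may extend the $z$-integral to $\mathbb R$ and the $q$-sum to infinity. Thus
$$r(n)=\mathfrak S(n)\mathfrak J(n)+O(N^{3/2+C\delta}),\tag{14}$$
where $\mathfrak S(n)=\sum_qq^{-4}K_q(0,0)$ and $\mathfrak J(n)=\int\mathcal I(z,0)\,dz$.

The gradient of $F$ does not vanish on the supports of $W$ and $W_n$. By Fourier inversion, $\mathfrak J(n)$ is therefore the value at $n$ of the density $0\le\mathfrak J\in C_c^\infty(\mathbb R)$ of the image of $W\,dx$ under $F$. We fix $\delta$ so small that the errors in (14) sum to $O(N^{7/4})$.

### 6.3. The singular series

Factor $\mathfrak S=\mathfrak S_1\mathfrak S_2$ into the sums over $(q,\mathcal D)=1$ and over $q\mid\mathcal D^\infty$. By (12) and the formula for Ramanujan sums,
$$\mathfrak S_1(n)=\prod_{p\nmid\mathcal D}\Big(1-\frac{\chi(p)}{p^2}\Big)\sum_{j=0}^{v_p(n^*)}\frac{\chi(p)^j}{p^j}.$$
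Hence $1/\log\log N\ll\mathfrak S_1(n)\ll\log\log N$. Also $\mathfrak S_2(n)\ge0$, since it is a product of local densities. It remains to prove
$$\sum_n\mathfrak S_2(n)\mathfrak J(n)\asymp N^2.\tag{15}$$

By Poisson summation, the left side equals
$$\sum_{q\mid\mathcal D^\infty}\ \sum_{a\in\mathbb Z,\ (a,q)=1}q^{-4}\mathcal G_q(a,0)\,\widehat{\mathfrak J}(a/q),\qquad\widehat{\mathfrak J}(z)=\int W(x)e(-zF(x))\,dx.$$
The term $a=0$, $q=1$ is $\int W\asymp N^2$.

Use the coordinates $x+\theta=(N^2+s)^{1/2}\omega$ with $Q(\omega)=1$. On the support of $W$ we have $s=O(1)$, and $F/\tau=N^2+s-Q(\theta)-E$. The $s$-derivatives of $E$ are $O(N^{\delta-2})$. Two integrations by parts in $s$ give $\widehat{\mathfrak J}(z)\ll N^2(1+\tau|z|)^{-2}$. Hence
$$\sum_{a\ne0}|\widehat{\mathfrak J}(a/q)|\ll N^2q/\tau.$$

If a prime $p$ divides $(q,d)$, the substitution $x\mapsto x+(q/p)h$ multiplies $\mathcal G_q(a,0)$ by $e(a\beta\cdot h/p)$. As $\beta\not\equiv0\pmod p$, the sum vanishes.

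Suppose then that $(q,d)=1$. Let $e_1\mid e_2\mid e_3\mid e_4$ be the elementary divisors of the Hessian of $F_0$. Primitivity gives $e_1\le2$, and $e_2^3\le e_1e_2e_3e_4\ll\tau^4$. By (11),
$$|\mathcal G_q(a,0)|\le q^2\prod_i(q,e_i)^{1/2}\ll q^2\tau^{2/3}(q,e_4).$$
The terms with $a\ne0$ therefore contribute
$$\ll N^2\tau^{-1/3}\sum_{q\mid(2e_4)^\infty}\frac{(q,e_4)}q\ll N^2\tau^{-1/3}\prod_{p^j\|e_4}(j+2)\ll N^2\tau^{-1/4}.$$
This is $o(N^2)$ by (10). So (15) holds, which proves Proposition B and completes the proofs of Theorems 1 and 2 and Corollary 3. ∎
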